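\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\0}{\boldsymbol 0}
\newcommand{\bn}{\boldsymbol n}
\DeclareMathOperator{\osc}{osc}

\title{Non-existence of bi-infinite polymers in general planar environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
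For the directed polymer on $\Z^2$, it is expected that in almost every environment all Gibbs measures on bi-infinite paths are carried by horizontal and vertical lines. This is known for the exactly solvable inverse-gamma polymer. We prove it for all i.i.d.\ weights with a finite moment of order larger than two, with no hypothesis on the limiting free energy. We deduce a quenched answer to the midpoint problem which is uniform in the endpoints. Away from the axial directions independence is not needed: the result holds in every bounded stationary environment, a generality in which its zero temperature analogue is false. We also show that, simultaneously for all slopes, the exponentiated Busemann functions with a given slope span a space of dimension at most two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The directed polymer is the positive temperature version of last passage percolation (LPP). A geodesic is replaced by a probability measure on paths, and an infinite geodesic by a Gibbs measure on infinite paths. A basic prediction for planar models of both kinds is that there are many semi-infinite objects but no non-trivial bi-infinite ones. At zero temperature, bigeodesics with prescribed directions were studied in \cite{LN96,DH17,AH16}. All directions were handled at once for exponential LPP in \cite{BHS22,BBS20}, and a recent preprint \cite{OAI26} does this for planar first passage percolation with continuous i.i.d.\ weights under a moment condition.

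Less is known at positive temperature. For general i.i.d.\ weights, Janjigian and Rassoul-Agha \cite{JR20} ruled out bi-infinite polymer measures which are translation covariant. Under a regularity assumption on the limiting free energy, they also ruled out those with a given deterministic direction. This leaves open the main difficulty, namely measures whose direction depends on the environment. Busani and Sepp\"al\"ainen \cite{BS22} overcame it for inverse-gamma weights, using the explicit joint law of the Busemann functions of that model. To our knowledge this is the only case with i.i.d.\ disorder in which the problem has been solved.

In this paper we solve it for general weights. Our first result (Theorem \ref{thm:iid}) covers all i.i.d.\ environments with more than two moments. It implies a polymer version of the midpoint problem of \cite{BKS03} in which the endpoints may be chosen after looking at the environment (Corollary \ref{cor:midpoint}). Our second result (Theorem \ref{thm:stationary}) removes independence for paths which stay away from the axial directions. The third (Theorem \ref{thm:two}) concerns Busemann functions with a common slope.

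The method comes from the work of Bal\'azs, Basu and Bhattacharjee \cite{BBB23} on geodesic trees; see also \cite{BHS22}. They bound the probability that the origin has a special property by averaging over translations, and then use the ordering of geodesics to count the special vertices in a window. The window is a line segment for the midpoint problem and a space-time box for intersecting geodesics. We use both versions. In \cite{BBB23} the counts rest on estimates from integrable probability. Here they are replaced by deterministic bounds, and the principal new input is the area inequality of Lemma \ref{lem:area}. We make no use of \cite{OAI26}, and we have not compared our proof with the one given there.

\subsection{Statement of main results}
An environment is a family $\omega=(\omega_x)_{x\in\Z^2}$ of real numbers. The inverse temperature is absorbed in $\omega$. All paths take steps $e_1=(1,0)$ and $e_2=(0,1)$. For a path $\gamma$ from $u$ to $v$, put
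\[
W(\gamma):=\exp\Big(\sum_{x\in\gamma\setminus\{v\}}\omega_x\Big),\qquad
Z(u,v):=\sum_{\gamma:u\to v}W(\gamma),\qquad
Q_{u,v}(\gamma):=\frac{W(\gamma)}{Z(u,v)}.
\]
Thus $Z(u,u)=1$, and $Z(u,v)=0$ unless $u\le v$ coordinatewise. The random path is always denoted by $\pi$. A probability measure $\Pi$ on bi-infinite paths is a \emph{Gibbs measure} if
\begin{equation}\label{eq:gibbs}
\Pi(\gamma\subset\pi)=\Pi(u,v\in\pi)\,Q_{u,v}(\gamma)
\end{equation}
for all $u\le v$ and all $\gamma:u\to v$. Equivalently, any finite portion of $\pi$, given the rest, has the law $Q$ determined by its endpoints. The point mass on a horizontal or vertical line is a Gibbs measure in every environment.

\paragraph{\textbf{Notations}}
For $x=(x_1,x_2)$ let $\phi(x)=x_1+x_2$ and $|x|=\max(|x_1|,|x_2|)$. Put $\bn=(n,n)$, $\Lambda_n=\{x:|x|\le n\}$ and $\cL_t=\{x:\phi(x)=t\}$. Each line $\cL_t$ is ordered from left to right by the first coordinate, and $\pi_t$ is the vertex of $\pi$ on $\cL_t$. Squares are always intersected with $\Z^2$. We write $\osc_A f=\sup_Af-\inf_Af$. The shifts are $(T_x\omega)_y=\omega_{x+y}$. A random environment is \emph{stationary} if its law $\PP$ is invariant under every $T_x$. Measurability refers to the completion of $\PP$.

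\begin{theorem}\label{thm:iid}
Let the weights be i.i.d.\ with $\E|\omega_{\0}|^p<\infty$ for some $p>2$. Then almost surely every Gibbs measure is carried by the set of horizontal and vertical lines.
\end{theorem}

\begin{corollary}\label{cor:midpoint}
Under the same assumptions, almost surely, for every $\epsilon\in(0,\frac12)$,
\[
\lim_{n\to\infty}\sup\big\{Q_{u,v}(\0\in\pi):\ u\le\0\le v,\ \phi(u)\le-n,\ \phi(v)\ge n,\ \min(v_1,v_2)\ge\epsilon\phi(v)\big\}=0.
\]
\end{corollary}

Call a bi-infinite path \emph{non-axial} if $\liminf_{|t|\to\infty}(\pi_t\cdot e_i)/t>0$ for $i=1,2$. Such a path need not have an asymptotic direction. For these paths we only require the growth condition
\begin{equation}\label{eq:linear}
\sup_{n\ge1}\ \frac1n\max_{\gamma\subset\Lambda_n}\sum_{x\in\gamma}|\omega_x|<\infty,
\end{equation}
which holds, for example, whenever the weights are bounded.

\begin{theorem}\label{thm:stationary}
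Let $\omega$ be stationary and satisfy \eqref{eq:linear} almost surely. Then almost surely every Gibbs measure gives probability zero to the set of non-axial paths.
\end{theorem}

This is false at zero temperature. Let $\omega_x=1$ if $x_1-x_2\in\{0,1\}$ modulo $4$, let $\omega_x=0$ otherwise, and apply a uniform random shift. The staircases of weight one are then non-axial bigeodesics.

A function $H$ on $\Z^2$ is \emph{harmonic} if
\begin{equation}\label{eq:harmonic}
H(x)=e^{\omega_x}\big(H(x+e_1)+H(x+e_2)\big)\qquad\text{for all }x.
\end{equation}
We call $H:\Z^2\to(0,\infty)$ a \emph{Busemann function} if there are vertices $v^n\in\cL_n$, $n\ge1$, with both coordinates tending to infinity, such that
\[
\frac{H(x)}{H(y)}=\lim_{n\to\infty}\frac{Z(x,v^n)}{Z(y,v^n)}\qquad\text{for all }x,y.
\]
The name usually refers to the logarithm of this ratio. Busemann functions are harmonic. We say that $H$ has \emph{slope} $m\in\R^2$ if $\log H(x)=m\cdot x+o(|x|)$.

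\begin{theorem}\label{thm:two}
Let $\omega$ be stationary. Almost surely, for all $m\in\R^2$ simultaneously, the Busemann functions of slope $m$ span a vector space of dimension at most two.
\end{theorem}

This is a positive temperature relative of the absence of three geodesics with the same direction, proved for exponential LPP in \cite{C11}. See \cite{JRS23,CD26} for further work on that question.

\subsection{Outline of the proofs}
We suppose that a Gibbs measure exists and attach one to each vertex in a translation covariant way. The measure attached to $x$ is concentrated near $x$, so a window of length $n$ carries order $n$ essentially different measures. We then show that there is room for only $o(n)$ of them.

\subsubsection{From Gibbs measures to pairs of Busemann functions}
A positive harmonic function $H$ is \emph{minimal} if every harmonic $H'$ with $0\le H'\le H$ is a multiple of $H$. A positive function $H$ is \emph{$K$-tame} if $|\log(H(x)/H(\0))|\le K|x|$ for all $x$, and \emph{tame} if this holds for some $K$. Let $\widehat\omega_x=\omega_{-x}$. A pair $(G,H)$ is \emph{admissible} if
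\begin{itemize}
\item $H$ is a tame minimal Busemann function for $\omega$;
\item $x\mapsto G(-x)$ is a tame minimal Busemann function for $\widehat\omega$;
\item the function $F:=\log G+\log H-\omega$ satisfies $\sum_{x\in\cL_t}e^{F(x)}<\infty$ for every $t$.
\end{itemize}
In the application $e^{F(x)}$ is the probability that the path visits $x$.

\begin{proposition}\label{prop:pair}
Let $\omega$ satisfy \eqref{eq:linear}. If some Gibbs measure gives positive probability to the non-axial paths, then an admissible pair exists.
\end{proposition}

\subsubsection{Averaging in space and time}
For positive functions, write $H\preceq H'$ if $H'/H$ is non-decreasing from left to right on every $\cL_t$. Write $H\prec H'$ if in addition they are not proportional. By planarity, any two Busemann functions are comparable.

A \emph{selection} is a function $H=H(\omega)$ on $\Z^2$ which depends measurably on $\omega$. Its \emph{translates} are $H_x(\omega)(y):=H(T_x\omega)(y-x)$. If $H(T_x\omega)$ is a Busemann function for $T_x\omega$, then $H_x(\omega)$ is one for $\omega$. The next result provides a substitute for the slope which almost determines the function.

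\begin{proposition}\label{prop:slope}
Let $\omega$ be stationary, and let $H$ be a selection which is almost surely a tame minimal Busemann function. There is a real random variable $s$ such that, with $s_x=s\circ T_x$, almost surely for all $x,y,z$,
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item if $H_x\preceq H_y$, then $s_x\le s_y$;
\item if $H_x\prec H_y\prec H_z$, then $s_x<s_z$.
\end{enumerate}
\end{proposition}

To prove it we assign to a triple of Busemann functions an area at each vertex, which measures their local linear independence. In a square of side $n$, triples with slopes in a common interval of length $\delta$ produce total area $O(\delta^2n^2)$. Summing over $O(1/\delta)$ intervals gives $O(\delta n^2)$. By averaging, triples with equal slopes produce no area at all. This also proves Theorem \ref{thm:two}.

\subsubsection{Averaging in space}
The main step towards Theorem \ref{thm:stationary} is the following.

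\begin{proposition}\label{prop:nopair}
In a stationary environment, almost surely there is no admissible pair.
\end{proposition}

We represent an admissible pair by a point in the plane, whose coordinates are the increments of $\log H$ and $\log G$ across a window of length of order $n$. These points lie in a square of side $O(n)$, which we cut into cells of a large fixed side $M$. By minimality, two pairs in the same cell have the maxima of their functions $F$ at the same place. By Proposition \ref{prop:slope} and stationarity, each diagonal of cells has at most two occupied cells. So there are only $O(n/M)$ locations for the maxima, whereas translation invariance requires order $n$ of them.

\subsubsection{The axial directions}
Independence is used only to verify \eqref{eq:linear} and to prove the following statement.

\begin{proposition}\label{prop:axis}
Under the assumptions of Theorem \ref{thm:iid}, almost surely,
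\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\displaystyle\lim_{\epsilon\downarrow0}\limsup_{n\to\infty}\max\{Q_{\0,v}(e_2\in\pi):v\in\cL_n,\ 0\le v_2\le\epsilon n\}=0$;
\item $\displaystyle\lim_{k\to\infty}\limsup_{n\to\infty}\max\{Q_{\0,v}(ke_1\in\pi):v\in\cL_n,\ \epsilon n\le v_2\le n\}=0$ for every $\epsilon\in(0,1)$.
\end{enumerate}
\end{proposition}

\begin{remark}
The proof gives no rate in Corollary \ref{cor:midpoint}. For dependent environments we make no claim about paths which approach an axial direction.
\end{remark}

\paragraph{\textbf{Organisation of this paper}}
Section \ref{sec:prelim} contains the ordering of Busemann functions and the proof of Proposition \ref{prop:pair}. Theorem \ref{thm:two} and Proposition \ref{prop:slope} are proved in Section \ref{sec:slope}, and Proposition \ref{prop:nopair} and Theorem \ref{thm:stationary} in Section \ref{sec:nonaxial}. Section \ref{sec:axis} treats the axes and completes the proofs of Theorem \ref{thm:iid} and Corollary \ref{cor:midpoint}.

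\section{Busemann functions and extremal Gibbs measures}\label{sec:prelim}

This section uses standard planarity and Martin boundary arguments, for which we claim no novelty. See \cite{JR20,JRS26} for the theory of Gibbs measures on semi-infinite paths.

\subsection{Ordering}
We use the Lindstr\"om--Gessel--Viennot lemma \cite{GV85} in the following form. If $t\le n$, and $x^1,\dots,x^k\in\cL_t$ and $y^1,\dots,y^k\in\cL_n$ are both listed from left to right, then
\begin{equation}\label{eq:LGV}
\det\big(Z(x^i,y^j)\big)_{i,j=1}^k\ge0.
\end{equation}
For a square $B=y+[0,m]^2$ and a positive function $H$, put
\[
\sigma_B(H):=\log H(y+me_1)-\log H(y+me_2).
\]

\begin{lemma}\label{lem:order}
The following hold in every environment.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $H\preceq H'$ are positive and harmonic, then $r=H'/H$ satisfies $r(x+e_2)\le r(x)\le r(x+e_1)$ for all $x$. Hence $\osc_B\log r=\sigma_B(H')-\sigma_B(H)$ for every square $B$. If also $H'\preceq H$, then $r$ is constant.
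\item Any two Busemann functions are comparable under $\preceq$.
\item If $H^1\preceq H^2\preceq H^3$ are Busemann functions and $x^1,x^2,x^3\in\cL_t$ are listed from left to right, then $\det(H^j(x^i))\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:harmonic}, $r(x)$ is a convex combination of $r(x+e_2)$ and $r(x+e_1)$. This gives (i). The vertices defining two Busemann functions are in the same order for infinitely many $n$. Passing to the limit along these $n$ in \eqref{eq:LGV}, with $k=2$, gives (ii).

In (iii) the determinant vanishes if two of the functions are proportional. Otherwise, by the argument for (ii) and the last assertion of (i), the three defining vertices are in left to right order for all large $n$. Now apply \eqref{eq:LGV} with $k=3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pair}}
Every Gibbs measure is a mixture of extreme points of the set of Gibbs measures, and these are trivial on $\bigcap_n\sigma(\pi_t:|t|\ge n)$; see \cite{Dy78} or \cite[Chapter 7]{Ge11}. Being non-axial is a tail event. So there is an extremal Gibbs measure $\Pi$ carried by non-axial paths. By \eqref{eq:gibbs}, $\Pi(\gamma\subset\pi)>0$ for every finite path $\gamma$.

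By backward martingale convergence, we can fix a non-axial path, with vertices $u^n\in\cL_{-n}$ and $v^n\in\cL_n$, such that for every finite $\gamma:x\to y$,
\[
\Pi(\gamma\subset\pi)=\lim_{n\to\infty}\frac{Z(u^n,x)W(\gamma)Z(y,v^n)}{Z(u^n,v^n)}.
\]
Divide this formula for a single edge by the formula for one of its endpoints. This shows that $Z(x+e_i,v^n)/Z(x,v^n)$ and $Z(u^n,x)/Z(u^n,x+e_i)$ have positive finite limits. Hence
\[
H(x):=\lim_n\frac{Z(x,v^n)}{Z(\0,v^n)},\qquad g(x):=\Pi(\0\in\pi)\lim_n\frac{Z(u^n,x)}{Z(u^n,\0)}
\]
exist and are positive, and
\begin{equation}\label{eq:product}
\Pi(\gamma\subset\pi)=g(x)W(\gamma)H(y).
\end{equation}
Put $G=e^{\omega}g$. Then $H$ and $G(-\,\cdot)$ are Busemann functions for $\omega$ and $\widehat\omega$ respectively. Also $e^{F(x)}=g(x)H(x)=\Pi(x\in\pi)$ sums to one on each $\cL_t$.

Let $H'$ be harmonic with $0\le H'\le H$. The numbers $g(x)W(\gamma)H'(y)$ are consistent under extension of $\gamma$ at either end. They therefore define a finite measure which satisfies \eqref{eq:gibbs} and is dominated by $\Pi$. By extremality it is a multiple of $\Pi$, so $H'$ is a multiple of $H$. Thus $H$ is minimal, and the same argument applies to $G(-\,\cdot)$.

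It remains to prove tameness. Since $\pi$ is non-axial, there are $c>0$ and an integer $L$ such that for all large $n$,
\[
\Pi(\0\in\pi,\ \pi_{-Ln}\le-\bn,\ \pi_{Ln}\ge\bn)\ge c.
\]
So there are $u,v\in\Lambda_{Ln}$ with $u\le-\bn$, $v\ge\bn$ and
\[
g(u)Z(u,\0)Z(\0,v)H(v)\ge c(Ln+1)^{-2}.
\]
By \eqref{eq:linear}, $|\log Z(x,y)|\le Cn$ for all $x\le y$ in $\Lambda_{Ln}$, with $C$ independent of $n$. For $x,y\in\Lambda_n$ we have $g(x)\ge g(u)Z(u,x)$ and $H(y)\ge Z(y,v)H(v)$. Hence $g(x)H(y)\ge e^{-C'n}$. Since $gH\le1$ everywhere, both $H(y)/H(x)$ and $g(x)/g(y)$ are at least $e^{-C'n}$. So $H$ and $g$ are tame, and by \eqref{eq:linear} so is $G$. \qed

\subsection{Measurable selections}\label{sec:selection}
The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke95} states that an analytic subset of a product of Polish spaces has a universally measurable section over its projection. This applies to the sets of functions which we need. The set of $(\omega,H)$ such that $H$ is a Busemann function is the projection of a Borel set of triples $(\omega,H,(v^n))$. Having a slope is likewise an analytic condition. Tameness, summability, order and linear independence are Borel conditions. Finally, a positive harmonic $H$ fails to be minimal exactly when, for some $x$ and $k$, there is $r\in[0,1]^{\Z^2}$ with $rH$ harmonic and $|r(x)-r(\0)|\ge1/k$. For fixed $x$ and $k$ this condition on $(\omega,H)$ is closed, by compactness.

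\section{Busemann functions with a common slope}\label{sec:slope}

\subsection{An area inequality}
Fix an environment. For a vertex $x$ and a positive harmonic function $H$, put $z=x+e_1+e_2$ and
\[
P_x(H):=\Big(\frac{H(x+e_1)}{H(z)},\frac{H(x+e_2)}{H(z)}\Big)
=\Big(e^{\omega_{x+e_1}}\Big(1+\frac{H(x+2e_1)}{H(z)}\Big),\ e^{\omega_{x+e_2}}\Big(1+\frac{H(x+2e_2)}{H(z)}\Big)\Big).
\]
The second expression shows that the signed area of the triangle $P_x(H^1),P_x(H^2),P_x(H^3)$ is a positive multiple of
\begin{equation}\label{eq:minor}
\det\big(H^j(x+2e_2),\ H^j(z),\ H^j(x+2e_1)\big)_{j=1}^3 .
\end{equation}
If $H^1\preceq H^2\preceq H^3$ are Busemann functions, this triangle $\triangle$ is therefore degenerate or positively oriented, by Lemma \ref{lem:order}(iii). For such a triple we define
\begin{equation}\label{eq:area}
a_x(H^1,H^2,H^3):=\iint_\triangle\frac{d\alpha\,d\beta}{\alpha\beta}=\oint_{\partial\triangle}\log\alpha\;d\log\beta\ \ge0.
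\end{equation}
The second equality is Green's formula, with $\partial\triangle$ traversed in the order $1,2,3$.

\begin{lemma}\label{lem:nondegenerate}
If the Busemann functions $H^1\preceq H^2\preceq H^3$ are linearly independent, then $a_x(H^1,H^2,H^3)>0$ for some $x$.
\end{lemma}

\begin{proof}
Let $V=(H^1,H^2,H^3)/(H^1+H^2+H^3)$. By \eqref{eq:harmonic}, $V(y)$ is a convex combination of $V(y+e_1)$ and $V(y+e_2)$ with positive coefficients. So the affine hull of $V(\cL_t)$ increases with $t$. By linear independence, for some $t$ it is not contained in a line.

Read the values of $V$ along this $\cL_t$ and delete consecutive repetitions. Some three successive values are not collinear. Thus there are consecutive vertices of $\cL_t$ with values $A,B,\dots,B,C$, where $A,B,C$ are not collinear and $B$ occurs $k\ge1$ times. If $k\ge2$, the vertices of $\cL_{t-1}$ between them have values $A',B,\dots,B,C'$. Here $B$ occurs $k-1$ times, and $A'$ and $C'$ lie in the open segments $(A,B)$ and $(B,C)$. Repeating this we reach $k=1$. The determinant \eqref{eq:minor} is then non-zero for the corresponding $x$.
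\end{proof}

In the next lemma it is essential that the triple may change from vertex to vertex.

\begin{lemma}\label{lem:area}
Let $B=y+[0,m]^2$, let $H^1\preceq\dots\preceq H^k$ be Busemann functions, and put $D=\sigma_B(H^k)-\sigma_B(H^1)$. Then
\[
\sum_{x\in y+[0,m)^2}\ \max_{i\le j\le l}a_x(H^i,H^j,H^l)\le2D^2 .
\]
\end{lemma}

The proof is a discrete Stokes formula. Identities of this kind are familiar as conservation of the symplectic form for lattice variational equations \cite{MPS98}.

\begin{proof}
We may assume $k\ge3$. Normalise each $H^i$ to equal $1$ at the upper left corner of $B$. Let $\tau\mapsto H^{(\tau)}$ be the closed loop which interpolates linearly through $H^1,H^2,\dots,H^k,H^1$. It consists of positive harmonic functions.

For $0\le\lambda<\lambda'\le1$, the ratio $(1-\lambda'+\lambda'r)/(1-\lambda+\lambda r)$ increases with $r>0$. So the loop is $\preceq$-increasing until it reaches $H^k$, and $\preceq$-decreasing afterwards. Put $b=b^{(\tau)}=\log(H^{(\tau)}/H^1)$. By Lemma \ref{lem:order}(i),
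\begin{equation}\label{eq:brange}
0\le b\le D\qquad\text{on }B.
\end{equation}

The point $P_x(H^{(\tau)})$ traces the closed polygon with vertices $P_x(H^1),\dots,P_x(H^k)$. Let $A_x$ be the integral of $\log\alpha\,d\log\beta$ along it. Given $i<j<l$, take a triangulation of the abstract $k$-gon which contains the triangle $(i,j,l)$. It expresses $A_x$ as a sum of non-negative terms of the form \eqref{eq:area}. Therefore
\begin{equation}\label{eq:dominate}
A_x\ge\max_{i\le j\le l}a_x(H^i,H^j,H^l).
\end{equation}

For vertices $v,w$ define $\theta(v,w)=\oint b(v)\,db(w)$, the integral being in $\tau$. Integration by parts gives $\theta(v,w)=-\theta(w,v)$. Write $v=x+e_1$, $w=x+e_2$ and $z=x+e_1+e_2$. Additive constants do not affect integrals around a loop, so
\[
A_x=\oint\big(b(v)-b(z)\big)\,d\big(b(w)-b(z)\big)=\theta(v,w)+\theta(w,z)+\theta(z,v).
\]
On the other hand, \eqref{eq:harmonic} gives $\lambda e^{b(v)-b(x)}+(1-\lambda)e^{b(w)-b(x)}=1$, with $\lambda\in(0,1)$ independent of $\tau$. So $b(v)-b(x)$ is a fixed smooth function of $b(w)-b(x)$, and
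\[
0=\oint\big(b(v)-b(x)\big)\,d\big(b(w)-b(x)\big)=\theta(v,w)+\theta(w,x)+\theta(x,v).
\]
Subtracting, we find
\[
A_x=\theta(x,w)+\theta(w,z)+\theta(z,v)+\theta(v,x).
\]
This is the circulation of $\theta$ around the unit square at $x$. Hence $\sum_xA_x$ is the circulation of $\theta$ around the boundary of $B$.

That boundary consists of two down-right paths from the upper left to the lower right corner. Let $(u,u')$ be an edge of one of them. By Lemma \ref{lem:order}(i), $b(u')-b(u)$ increases along the loop from $0$ to a value $D_{u,u'}$, attained at $H^k$, and then decreases to $0$. With \eqref{eq:brange} this gives
\[
|\theta(u,u')|=\Big|\oint b(u)\,d\big(b(u')-b(u)\big)\Big|\le D\,D_{u,u'}.
\]
The numbers $D_{u,u'}$ add up to $D$ along each of the two paths. So $\sum_xA_x\le2D^2$, and \eqref{eq:dominate} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
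We now average in space and time. The statement is made in a form which also applies to Proposition \ref{prop:slope}.

\begin{lemma}\label{lem:average}
Let $\omega$ be stationary. Let $H^1\preceq H^2\preceq H^3$ be selections of tame Busemann functions, defined on an event $E$. Suppose that for a deterministic sequence $n_1<n_2<\cdots$,
\begin{equation}\label{eq:sublinear}
\lim_{J\to\infty}\frac1J\sum_{j=1}^J\frac1{n_j}\osc_{\Lambda_{n_j}}\log\frac{H^3}{H^1}=0\qquad\text{on }E.
\end{equation}
Then $H^1,H^2,H^3$ are linearly dependent almost surely on $E$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:nondegenerate} there are deterministic $x$, $\eta>0$ and $K$ such that
\[
E':=E\cap\{a_x(H^1,H^2,H^3)\ge\eta\}\cap\{H^1\text{ is $K$-tame}\}
\]
has positive probability. Fix $\delta>0$ and let $E_n=E'\cap\{\osc_{\Lambda_n}\log(H^3/H^1)\le\delta n\}$. By \eqref{eq:sublinear} and bounded convergence, the Ces\`aro means of $\PP(E_{n_j})$ tend to $\PP(E')$. Choose $n\ge2|x|+2$ with $\PP(E_n)\ge\PP(E')/2$. Put $m=\lfloor n/2\rfloor\ge n/3$ and $B=x+[0,m]^2$.

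Let $\mathcal N$ be the set of $w\in[0,m)^2$ with $T_w\omega\in E_n$. For $w\in\mathcal N$ we have $B\subset w+\Lambda_n$, and hence
\[
a_{x+w}(H^1_w,H^2_w,H^3_w)\ge\eta,\qquad|\sigma_B(H^1_w)|\le2Kn,\qquad0\le\sigma_B(H^3_w)-\sigma_B(H^1_w)\le\delta n.
\]
Cover $[-2Kn,2Kn]$ by at most $4K/\delta+1$ intervals of length $\delta n$. Group the elements of $\mathcal N$ according to the interval containing $\sigma_B(H^1_w)$. By Lemma \ref{lem:order}(ii), all the functions arising from one group can be listed in $\preceq$-increasing order. Lemma \ref{lem:area} applies to this list with $D\le2\delta n$. Therefore
\[
\eta|\mathcal N|\le(4K/\delta+1)\cdot8\delta^2n^2 .
\]
By stationarity $\E|\mathcal N|=m^2\PP(E_n)\ge n^2\PP(E')/18$. So $\eta\PP(E')\le144\,\delta(4K+\delta)$, which is false for small $\delta$.
\end{proof}

To prove Theorem \ref{thm:two}, let $E$ be the event that three linearly independent Busemann functions have a common slope. By Section \ref{sec:selection} we can select such a triple on $E$, in increasing order. The three functions are tame, and \eqref{eq:sublinear} holds with $n_j=j$. Hence $\PP(E)=0$. \qed

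\subsection{Proof of Proposition \ref{prop:slope}}
For a positive function $f$ and $y\in\Z^2$, define
\[
S_n(f,y):=\frac1{n^3}\sum_{w\in[-2n,-n)^2}\sigma_{y+w+[0,3n]^2}(f).
\]
If $f$ is tame, each summand is $O(n)$. So $S_n(f,y)$ is bounded in $n$. Changing $y$ by a fixed vector changes $O(n)$ summands, and thus
\begin{equation}\label{eq:base}
S_n(f,y)-S_n(f,y')\longrightarrow0\qquad\text{for all }y,y'.
\end{equation}
Each square in the sum contains $y+\Lambda_n$. By Lemma \ref{lem:order}(i), Busemann functions $f\preceq f'$ satisfy
\begin{equation}\label{eq:Sosc}
S_n(f',\0)-S_n(f,\0)\ge\frac1n\osc_{\Lambda_n}\log(f'/f)\ge0.
\end{equation}

Koml\'os' theorem \cite{Ko67} states that a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge almost surely. Apply it to $S_n(H,\0)/(1+\sup_k|S_k(H,\0)|)$. We obtain a deterministic sequence $(n_j)$ such that
\[
s:=\lim_{J\to\infty}\frac1J\sum_{j=1}^JS_{n_j}(H,\0)
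\]
exists and is finite almost surely. Since $S_n(H_x,x)=S_n(H,\0)\circ T_x$, it follows from \eqref{eq:base} that almost surely, for every $x$, $s_x$ is the Ces\`aro limit of $S_{n_j}(H_x,\0)$. Now \eqref{eq:Sosc} gives (i).

For (ii), fix $x,y,z$ and let $E=\{H_x\prec H_y\prec H_z,\ s_x=s_z\}$. By \eqref{eq:Sosc}, condition \eqref{eq:sublinear} holds almost surely on $E$. So the three functions are linearly dependent almost surely on $E$. Since they are positive, one of them is then a non-negative combination of the other two. By minimality it is proportional to one of those two, which is impossible on $E$. Hence $\PP(E)=0$. \qed

\section{Non-existence away from the axes}\label{sec:nonaxial}

Theorem \ref{thm:stationary} is immediate from Propositions \ref{prop:pair} and \ref{prop:nopair}. This section proves the latter.

\subsection{Proof of Proposition \ref{prop:nopair}}
Suppose that an admissible pair exists with positive probability. This event is shift invariant, so after conditioning on it we may assume that it has probability one. By Section \ref{sec:selection} there is a selection $(G,H)$ of an admissible pair. Its translates $(G_x,H_x)$ are all admissible. Put
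\[
F_x=\log G_x+\log H_x-\omega .
\]
Each $F_x$ tends to $-\infty$ at both ends of $\cL_0$. So the set $\mathcal M_x$ of its maximisers on $\cL_0$ is finite and non-empty.

Reflection through the origin reverses the order $\preceq$. Applying Lemma \ref{lem:order} in $\widehat\omega$, we see that the $G_x$ are pairwise comparable, and that $\osc_B\log(G_y/G_x)=\sigma_B(G_y)-\sigma_B(G_x)$ when $G_x\preceq G_y$. Let $(s_x)$ be given by Proposition \ref{prop:slope} for $(H_x)$. Applying that proposition in $\widehat\omega$ and changing the sign gives a field $s'_x=s'\circ T_x$ with properties (i) and (ii) for $(G_x)$. We need two lemmas.

\begin{lemma}\label{lem:chain}
Almost surely there are no $x,y,z$ with both $H_x\prec H_y\prec H_z$ and $G_x\prec G_y\prec G_z$.
\end{lemma}

Call the origin \emph{$(M,n)$-stable} if $\mathcal M_w\cap B\subset\mathcal M_{\0}$ for every $w\in\Z^2$ and every square $B\supset\Lambda_n$ such that
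\begin{equation}\label{eq:close}
\osc_B\log(H_w/H_{\0})\le M\quad\text{and}\quad\osc_B\log(G_w/G_{\0})\le M.
\end{equation}

\begin{lemma}\label{lem:stable}
For each $M>0$, almost surely the origin is $(M,n)$-stable for all large $n$.
\end{lemma}

We first complete the proof of the proposition. Choose positive integers $R$ and $K$ such that the event
\[
\mathsf{Reg}:=\{\mathcal M_{\0}\subset\Lambda_R,\ \text{and }G_{\0},H_{\0}\text{ are $K$-tame}\}
\]
has probability at least $3/4$. Put $M=64(2R+1)K$. Call $x\in\cL_0$ \emph{good} if, in the environment $T_x\omega$, the event $\mathsf{Reg}$ occurs and the origin is $(M,n)$-stable. Let $N$ be the number of good vertices in $\cL_0\cap\Lambda_n$. By Lemma \ref{lem:stable} and stationarity, for all large $n\ge R$,
\begin{equation}\label{eq:Nlower}
\E N\ge(2n+1)/2.
\end{equation}

Let $B=\Lambda_{2n}$. To a good $x\in\cL_0\cap\Lambda_n$ assign the \emph{cell}
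\[
(i_x,j_x):=\big(\lfloor\sigma_B(H_x)/M\rfloor,\ \lfloor\sigma_B(G_x)/M\rfloor\big).
\]
Suppose that good vertices $x$ and $y$ have the same cell. Then $\log(H_y/H_x)$ and $\log(G_y/G_x)$ have oscillation at most $M$ on $B$. Also $B\supset x+\Lambda_n$ and $\mathcal M_y\subset y+\Lambda_R\subset B$. Stability at $x$ gives $\mathcal M_y\subset\mathcal M_x\subset x+\Lambda_R$, and so $|x-y|\le2R$. Thus each cell is assigned to at most $2R+1$ good vertices.

Three distinct occupied cells with the same value of $i-j$ would be strictly increasing in both coordinates. They would give a triple of the kind excluded by Lemma \ref{lem:chain}. So each value of $i-j$ accounts for at most two occupied cells.

Finally, tameness gives $|\sigma_B(H_x)|\le4Kn$ and $|\sigma_B(G_x)|\le4Kn$. Hence $i_x-j_x$ takes at most $16Kn/M+3$ values. Altogether, almost surely,
\[
N\le2(2R+1)\Big(\frac{16Kn}M+3\Big)=\frac n2+6(2R+1).
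\]
This contradicts \eqref{eq:Nlower} for large $n$. \qed

\subsection{Proofs of the two lemmas}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
Such a triple has $s_x<s_z$ and $s'_x<s'_z$. So it suffices to show that, for fixed rationals $q,q'$, the shift invariant event
\[
A:=\{\text{there are }x,z\text{ with }s_x<q<s_z\text{ and }s'_x<q'<s'_z\}
\]
has probability zero.

Identify $k\in\Z$ with $(k,-k)\in\cL_0$, and write $\nabla_kf=f(k)-f(k-1)$. On $A$ define
\[
\Delta_k:=\sup_{w:\,s_w<q}\nabla_k\log H_w+\sup_{w:\,s'_w<q'}\nabla_k\log G_w-\nabla_k\omega .
\]
Let $x,z$ be as in the definition of $A$. If $s_w<q$ then $H_w\preceq H_z$, and if $s'_w<q'$ then $G_w\preceq G_z$. Hence
\[
\nabla_kF_x\le\Delta_k\le\nabla_kF_z\qquad\text{for all }k.
\]
Let $\Sigma$ be the function on $\Z$ with $\Sigma(0)=0$ and increments $\Delta_k$. Then $\Sigma(k)\le F_z(k)-F_z(0)$ for $k>0$, and $\Sigma(k)\le F_x(k)-F_x(0)$ for $k<0$. So $\Sigma$ tends to $-\infty$ in both directions and has a leftmost maximiser $k^*$.

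The definition of $\Delta_k$ does not involve $x$ or $z$, and $\Delta_k=\Delta_0\circ T_{(k,-k)}$. Therefore $\PP(A\cap\{k^*=k\})$ does not depend on $k$. This forces $\PP(A)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Otherwise there are $n_j\to\infty$, squares $B_j\supset\Lambda_{n_j}$ and vertices $w^j$ satisfying \eqref{eq:close}, together with points $y^j\in(\mathcal M_{w^j}\cap B_j)\setminus\mathcal M_{\0}$. Fix $y^*\in\mathcal M_{\0}$. For large $j$ we have $y^*\in B_j$, and $F_{w^j}(y^j)\ge F_{w^j}(y^*)$. By \eqref{eq:close}, $F_{\0}(y^j)\ge F_{\0}(y^*)-2M$. Only finitely many points of $\cL_0$ satisfy this inequality, so we may assume that $y^j=y$ is constant.

Normalise $H_{w^j}/H_{\0}$ to equal $1$ at the origin. Along a subsequence it converges pointwise to a function $r$ with $e^{-M}\le r\le e^M$, and $rH_{\0}$ is harmonic. Minimality gives $r\equiv1$. The same argument applies to $G_{w^j}/G_{\0}$. Passing to the limit in $F_{w^j}(y)\ge F_{w^j}(y^*)$, we get $F_{\0}(y)\ge F_{\0}(y^*)$. So $y\in\mathcal M_{\0}$, a contradiction.
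\end{proof}

\section{Independent weights and the axial directions}\label{sec:axis}

In this section the weights are as in Theorem \ref{thm:iid}. Adding a constant to all of them does not change the polymer measures, so we assume $\E\omega_{\0}=0$. We compare with stationary harmonic functions obtained as weak limits, following the approach of \cite{DH14,JR20}.

We use the following theorem of Martin \cite{M02}. Let $(X_x)_{x\in\Z^2}$ be i.i.d.\ and non-negative, with $I=\int_0^\infty\PP(X_{\0}>t)^{1/2}dt<\infty$. Let $N_X(n)$ be the largest sum of $X$ over a connected set of $n$ vertices containing the origin. Then $N_X(n)/n$ converges almost surely and in $L^1$ to a constant which is at most $cI$, where $c$ is universal. By Markov's inequality, $I\le C_p\|X_{\0}\|_p$.

Write $N(n)=N_{|\omega|}(n)$. A path in $\Lambda_n$ lies in a connected set of $7n$ vertices containing the origin. So \eqref{eq:linear} holds almost surely.

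\subsection{Proof of Proposition \ref{prop:axis}}
For $\epsilon\in(0,\frac12)$, let $\cP_{n,\epsilon}$ be the set of $n$-step paths from $\0$ with at most $\epsilon n$ vertical steps.

\begin{lemma}\label{lem:flat}
There are constants $\rho(\epsilon)$, tending to $0$ as $\epsilon\downarrow0$, such that for each $\epsilon$, almost surely for all large $n$,
\[
|\cP_{n,\epsilon}|\le e^{\rho(\epsilon)n}\qquad\text{and}\qquad\max_{\gamma\in\cP_{n,\epsilon}}|\log W(\gamma)|\le\rho(\epsilon)n.
\]
\end{lemma}

\begin{proof}
We have $|\cP_{n,\epsilon}|\le e^{hn}$, where $h=-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)$. Put $L=h^{-1/4}$. Write $\omega=\omega'+\omega''$, where $\omega'_x$ is $\omega_x1_{\{|\omega_x|\le L\}}$ minus its mean.

By Hoeffding's inequality, a sum of $n$ of the $\omega'_x$ exceeds $4L\sqrt h\,n$ in absolute value with probability at most $2e^{-2hn}$. By the Borel--Cantelli lemma, eventually no path in $\cP_{n,\epsilon}$ has such a sum. By Martin's theorem, the contribution of $\omega''$ to any of these paths is eventually at most $(cC_p\|\omega''_{\0}\|_p+h)n$. The quantities $h$, $L\sqrt h$ and $\|\omega''_{\0}\|_p$ all tend to zero with $\epsilon$.
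\end{proof}

For a positive harmonic function $H$ put $\kappa_i(x)=\log H(x)-\log H(x+e_i)-\omega_x$, $i=1,2$. Then $e^{-\kappa_1}+e^{-\kappa_2}=1$. In particular $\kappa_1$ and $\kappa_2$ are positive.

\begin{lemma}\label{lem:stationaryH}
For each $\delta>0$ there is a coupling of $\omega$ with a positive harmonic function such that $(\kappa_1,\kappa_2)$ is stationary and $\E\kappa_1(\0)\le\delta$.
\end{lemma}

\begin{proof}
For $\theta>0$ and $\phi(x)\le m$, let
\[
\Phi_m(x)=\sum_{v\in\cL_m}Z(x,v)e^{-\theta v_2},\qquad f_m=\E\log\Phi_m(\0)\quad(m\ge0).
\]
By Lemma \ref{lem:flat}, $\Phi_n(\0)\le e^{2\rho(\epsilon)n}+2^ne^{N(n)-\theta\epsilon n}$ for large $n$. Choose $\epsilon$ with $2\rho(\epsilon)\le\delta$, and then $\theta$ so large that the second term tends to zero almost surely. Since $n^{-1}\log\Phi_n(\0)\le\log2+N(n)/n$ and the right side converges in $L^1$, Fatou's lemma gives $\limsup f_n/n\le\delta$.

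Define $\kappa^m_i(x)$ from $\Phi_m$ when $\phi(x)<m$, and put $\kappa_i^m(x)=\log2$ otherwise. By stationarity of $\omega$, for $m\ge1$,
\[
\E\kappa^m_1(\0)=f_m-f_{m-1},\qquad\E\kappa^m_2(\0)=f_m-f_{m-1}+\theta .
\]
Let $U$ be uniform on $\{1,\dots,n\}$ and independent of $\omega$. Then $\E\kappa_1^U(\0)=f_n/n$ and $\E\kappa_2^U(\0)=f_n/n+\theta$. A shift by $x$ has the same effect on the law of $(\omega,\kappa_1^U,\kappa_2^U)$ as replacing $U$ by $U-\phi(x)$. So it changes this law by at most $|\phi(x)|/n$ in total variation. These laws are therefore tight, and any subsequential limit is stationary with $\E\kappa_1(\0)\le\delta$.

The limit satisfies $e^{-\kappa_1}+e^{-\kappa_2}=1$. Moreover the increments $\omega_x+\kappa_i(x)$ have zero circulation around every unit square. So they are the increments of $-\log H$ for a positive harmonic function $H$.
\end{proof}

Take $H$ from Lemma \ref{lem:stationaryH}. By harmonicity, $p_n(v):=Z(\0,v)H(v)/H(\0)$ is a probability distribution on $\{v\in\cL_n:v\ge\0\}$. For $v$ in this set and $k\le n$, let
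\[
q_k(v):=Q_{\0,v}(ke_1\in\pi)=\frac{Z(\0,ke_1)Z(ke_1,v)}{Z(\0,v)}.
\]
Write $Z(\0,v)=\sum_{y\in\cL_k}Z(\0,y)Z(y,v)$ and apply \eqref{eq:LGV} to the pairs $y,ke_1$. This shows that $q_k(v)$ is non-decreasing from left to right. Also
\begin{equation}\label{eq:mixture}
\sum_vp_n(v)q_k(v)=\exp\Big(-\sum_{0\le j<k}\kappa_1(je_1)\Big).
\end{equation}
Let $\gamma^i_v$ be the path from $\0$ to $v$ which takes all its $e_i$-steps first. Summing the increments of $\log H$ along it gives
\begin{equation}\label{eq:pbound}
p_n(v)\le\frac{Z(\0,v)}{W(\gamma^i_v)}\exp\Big(-\sum_{0\le j<v_i}\kappa_i(je_i)\Big),\qquad i=1,2.
\end{equation}
By the ergodic theorem, the averages of $\kappa_i(je_i)$ over $0\le j<m$ converge almost surely to a limit $\bar\kappa_i\in(0,\infty]$.

\emph{Proof of (i).} Let $\epsilon$ be rational. By Lemma \ref{lem:flat} and \eqref{eq:pbound}, for large $n$ and $v_2\le\epsilon n$,
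\[
p_n(v)\le\exp\Big(3\rho(\epsilon)n-\sum_{0\le j<n/2}\kappa_1(je_1)\Big).
\]
Hence $p_n(\{v_2\le\epsilon n\})\to0$ as soon as $6\rho(\epsilon)<\bar\kappa_1$. For such $\epsilon$ and large $n$, the monotonicity of $q_1$ and \eqref{eq:mixture} give
\[
\tfrac12\max_{v_2\le\epsilon n}\big(1-q_1(v)\big)\le1-e^{-\kappa_1(\0)}\le\kappa_1(\0).
\]
So the limit in (i) has expectation at most $2\delta$. It depends only on $\omega$, and $\delta$ is arbitrary. Hence it vanishes almost surely.

\emph{Proof of (ii).} Fix $\epsilon$. There is a constant $C$ such that, almost surely for large $n$, $Z(\0,v)/W(\gamma_v^2)\le2^ne^{2N(n)}\le e^{Cn}$. By \eqref{eq:pbound}, $p_n(\{v_2\ge\epsilon n\})\to0$ on the event $\{\epsilon\bar\kappa_2>C\}$. On this event, for each $k$ and large $n$,
\[
\tfrac12\max_{v_2\ge\epsilon n}q_k(v)\le\exp\Big(-\sum_{0\le j<k}\kappa_1(je_1)\Big),
\]
and the right side tends to $0$ as $k\to\infty$.

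Now $e^{-\kappa_2}=1-e^{-\kappa_1}\le\kappa_1$. By Jensen's inequality, $e^{-\bar\kappa_2}$ is at most the limiting average of $\kappa_1(je_2)$, which has mean at most $\delta$. So $\PP(\epsilon\bar\kappa_2>C)\ge1-\delta e^{C/\epsilon}$. Letting $\delta\downarrow0$ proves (ii) for this $\epsilon$. It is enough to consider rational $\epsilon$. \qed

\subsection{Proof of Theorem \ref{thm:iid}}
Fix an environment in which the conclusion of Theorem \ref{thm:stationary} holds. Assume also that Proposition \ref{prop:axis} holds for all its translates, and for their images under exchange of the axes and reflection through the origin. Almost every environment has these properties.

Let $\Pi$ be a Gibbs measure, and let $A=\{\liminf_{n\to\infty}(\pi_n\cdot e_2)/n=0\}$. Fix $x\in\cL_t$, and for $n>t$ let $\mathcal G_n=\sigma(\pi_m:m\le t\text{ or }m\ge n)$. Then
\[
\Pi(x,x+e_2\in\pi\mid\mathcal G_n)=1_{\{x\in\pi\}}\,Q_{x,\pi_n}(x+e_2\in\pi).
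\]
This backward martingale converges $\Pi$-almost surely to the conditional probability given $\bigcap_n\mathcal G_n$. By Proposition \ref{prop:axis}(i) the limit is zero on $A$. Since $A\in\bigcap_n\mathcal G_n$, we get $\Pi(A\cap\{x,x+e_2\in\pi\})=0$ for every $x$. Thus almost every path in $A$ is a horizontal line.

By symmetry the same reasoning applies to the other axis and to $n\to-\infty$. So $\Pi$-almost every path is a horizontal line, a vertical line, or non-axial. The last case has probability zero by Theorem \ref{thm:stationary}. \qed

\subsection{Proof of Corollary \ref{cor:midpoint}}
Work in the same environment. We first claim that for each vertex $x$,
\begin{equation}\label{eq:turn}
\lim_{n\to\infty}\sup\{Q_{u,v}(\pi\text{ turns at }x):u\le v,\ \phi(u)\le-n,\ \phi(v)\ge n\}=0.
\end{equation}
If not, take endpoints $u^j,v^j$ going to infinity along which this probability stays bounded below. Pass to a subsequence such that $\nu(\gamma)=\lim_jQ_{u^j,v^j}(\gamma\subset\pi)$ exists for every finite path $\gamma$. These numbers are consistent under extension of $\gamma$ at either end, and $\sum_{y\in\cL_0}\nu(y)\le1$ by Fatou's lemma. They define a finite measure on bi-infinite paths which satisfies \eqref{eq:gibbs} and charges paths turning at $x$. After normalisation this contradicts Theorem \ref{thm:iid}.

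A path through $\0$ either turns within the next $k$ steps or visits one of $ke_1$, $ke_2$. So for $\phi(v)\ge k$,
\[
Q_{u,v}(\0\in\pi)\le\sum_{x\in\Lambda_k}Q_{u,v}(\pi\text{ turns at }x)+Q_{\0,v}(ke_1\in\pi)+Q_{\0,v}(ke_2\in\pi).
\]
Take the supremum over $u$ and $v$, and let $n\to\infty$ using \eqref{eq:turn}. Then let $k\to\infty$, using Proposition \ref{prop:axis}(ii) and its version with the axes exchanged. \qed

\end{document}
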